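# THE EXPONENTS OF DEHN FUNCTIONS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We determine the real numbers $\alpha$ for which $n^\alpha$ is the Dehn function of a finitely presented group. Apart from $1$, they are the numbers $\alpha\ge2$ that agree to within $O(1/\log\ell)$ with the value of a two-move game on strings of length $\ell$ with polynomial-time payoff. Earlier descriptions of this set were complete only under hypotheses such as $\mathbf P=\mathbf{NP}$. The proof realises the radius of an automatic graph as a factor of a Dehn function.

**Introduction.**

The *isoperimetric spectrum* $\mathrm{IP}$ is the set of $\alpha\ge1$ such that some finitely presented group has Dehn function $\simeq n^\alpha$. It is countable, and by a theorem of Gromov it misses the interval $(1,2)$ (see [Gr], [Bo]). Bridson [Br] showed that it contains infinitely many non-integers. It was later shown to be dense in $[2,\infty)$ [BB] and to contain every rational number in that interval [BBFS].

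The strongest results to date are due to Sapir, Birget and Rips [SBR] for $\alpha\ge4$ and to Olshanskii [Ol] for $\alpha\geq 2$. If $k$ digits of $\alpha\geq 2$ can be computed in time $2^{O(2^k)}$, then $\alpha\in\mathrm{IP}$. Conversely, every member of $\mathrm{IP}$ can be computed in triply exponential time. It is asked in [SBR] whether the sufficient condition is also necessary. Sapir [Sa], using an observation of Jeřábek, proved that it is if $\mathbf P=\mathbf{NP}$, or if $\mathbf E=\mathbf\Sigma_2^{\mathbf E}$.

Our aim is to describe $\mathrm{IP}$ without any hypothesis. Call a real number $\alpha$ a *max–min number* if there is a rational-valued function $\mu$ of two binary strings, computable in polynomial time, such that
$$\max_{x\in\{0,1\}^\ell}\ \min_{y\in\{0,1\}^\ell}\ \mu(x,y)=\alpha+O(1/\log\ell).$$

**Theorem A.** *A real number $\alpha\geq 1$ lies in $\mathrm{IP}$ if and only if either $\alpha=1$, or $\alpha\ge2$ and $\alpha$ is a max–min number.*

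The numbers computable in time $2^{O(2^k)}$ are the case in which $\mu$ depends only on $\ell$. Necessity in Theorem A is a variant of arguments in [SBR] and [Sa]. The substance of the theorem is sufficiency, above all for $2<\alpha<4$, where the general realisation theorem of [SBR] is unavailable. We deduce it from the following result, whose terms are defined in (1.1).

**Theorem B.** *Let $g$ be the radius of an automatic graph. Suppose that for large $m$ the ratio $g(m)/h(m)$ lies between two positive constants, where $h\ge1$ is non-decreasing. Then there is a finitely presented group with Dehn function $\simeq n^2h(n)$.*

Theorem A gives closure properties of the spectrum. It also shows that a positive answer to the question in [SBR] would force a collapse of complexity classes. (By Sapir's theorem, a negative answer would imply $\mathbf P\ne\mathbf{NP}$.)

**Theorem C.** (1) *If $\alpha,\beta\in\mathrm{IP}$ then $\alpha+\beta$ and $\alpha\beta$ lie in $\mathrm{IP}$, and so does every rational multiple of $\alpha$ that is at least $2$.*

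(2) *Suppose that every member of $\mathrm{IP}$ is computable in time $2^{O(2^k)}$. Then every set of positive integers $k$ that is accepted by a $\Sigma_2$-machine in time $2^{O(4^k)}$ is decidable deterministically in time $2^{O(4^k)}$.*

The proof of Theorem B uses neither $S$-machines nor the results of [SBR] and [Ol], but it takes two ideas from those papers. One is to encode a configuration, repeated many times, in a conjugate of a single "hub" relator. The other is to eliminate unwanted words by transferring one tape into another. Our computations are performed by four-way deterministic tiles (cf. [KP], [Lu]). These preserve length, which makes the upper bound short. All growth is confined to one fixed group $H$, which is virtually a Bestvina–Brady group (cf. [DL]).

**Section 1: Definitions.**

Given a finite presentation and a word $w$ representing $1$, let $Area(w)$ be the least number of 2-cells in a van Kampen diagram for $w$. The Dehn function is $f(n)=\max_{|w|\le n}Area(w)$. We write $f_1\preceq f_2$ if $f_1(n)\le Kf_2(Kn+K)+Kn+K$ for some $K$, and $f_1\simeq f_2$ if also $f_2\preceq f_1$. Throughout, $K$ is a constant that may change from line to line. We use corridors, Britton's lemma and normal forms for amalgams freely (see [LS], [Br]).

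*1.1 Definition.* An *automatic graph* consists of a finite alphabet $\Sigma$, a letter $o\in\Sigma$, and a regular language $\mathcal R$ over $\Sigma\times\Sigma$. We regard $\mathcal R$ as a set of pairs of words of equal length. Let $\mathcal G_m$ be the undirected graph on $\Sigma^m$ whose edges are the pairs in $\mathcal R$. The *radius* $g(m)$ is the greatest distance from $o^m$ to a vertex in its component of $\mathcal G_m$.

Fix $N=400$. For a finite alphabet $X$, a further letter $q$, and a set of reduced words $\Omega\subset F(X)$, put
$$B(\Omega)=\langle X,q\mid (qc)^N,\ c\in\Omega\rangle .$$
By a relator we mean a cyclic permutation of some $(qc)^{\pm N}$. A subword of a relator that contains two letters $q^{\pm1}$ contains $(qcq)^{\pm1}$, and so determines $c$. Hence the presentation satisfies $C'(2/N)$. Greendlinger's lemma [LS, V.4.4] gives:

(1.2) *Every non-empty reduced word representing $1$ in $B(\Omega)$ shares a subword of length greater than $(N-6)|qc|$ with a relator coming from some $c\in\Omega$.*

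In particular $(qc)^N\ne1$ in $B(\Omega)$ if $c\notin\Omega$. A *Dehn move* replaces a subword that is more than three quarters of a relator by the inverse of the remainder. A word is *taut* if it is freely reduced and admits no Dehn move.

*1.3 Definition.* A finite connected directed graph with edges labelled by $X\cup\{q\}$ is *admissible* if exactly one edge is labelled $q$ and the graph is folded in the sense of [St]. That is, distinct edges with the same label have distinct initial vertices and distinct terminal vertices. Paths may cross edges in either direction.

**1.4 Lemma.** *Let $\Gamma$ be admissible.*

(1) *A closed path whose label is trivial in $B(\Omega)$ is homotopic to a product of conjugates of $\pm N$-th powers of closed paths labelled $qc$, with $c\in\Omega$.*

(2) *If a taut word $u$ is equal in $B(\Omega)$ to the label of a path from $v$ to $v'$, then $u$ itself labels a path from $v$ to $v'$.*

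*Proof.* Since there is only one $q$-edge, a path labelled $qcq$ begins with a closed path labelled $qc$. Since $\Gamma$ is folded, a path labelled by a subword of a relator containing $(qcq)^{\pm1}$ must wind around this closed path. So every Dehn move on the label of a path is realised by splicing in a $\pm N$-th power of such a closed path. Now (1) follows from (1.2) by induction on length.

For (2), choose a reduced path from $v$ to $v'$ with label $u'=u$ in $B(\Omega)$, such that the reduced form $W$ of $uu'^{-1}$ is as short as possible. Suppose that $W$ is non-empty, and consider the subword given by (1.2). At most $\frac34N|qc|$ of its letters come from $u$, so the part that comes from $u'^{-1}$ contains $(qcq)^{\pm1}$. Splicing the inverse relator into the path at that place shortens $W$, a contradiction. $\square$

*1.5 Definition.* A *rule* is a graph with two admissible labellings $\lambda_1,\lambda_2$ that have the same $q$-edge. It *joins* the reduced words $c,c'\in F(X)$ if some closed path has labels $qc$ and $qc'$. Words that are joined have the same length and the same sequence of signs.

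**Section 2: The groups $H$ and $G$.**

Let
$$A=\langle t,a,z,b\mid [t,a],\,[a,z],\,[z,b]\rangle,\qquad t'=a^{-1}t,\quad s=bz,\quad s'=az .$$
Let $P$ be the free group on $t,s$. Define $L,R:P\to A$ by $L(t)=t$, $L(s)=s$, $R(t)=t'$, $R(s)=s'$. Both maps are injective, because both are sections of the map $\pi:A\to P$ that kills $a$ and $b$, fixes $t$ and sends $z$ to $s$. Put
$$M=\langle A,q\mid tq=qt',\ sq=qs'\rangle,\qquad H=M/\langle\!\langle q^N\rangle\!\rangle .$$
Writing $D(x)=R(x)^{-1}L(x)$, we have
$$L(x)^{-1}qL(x)=qD(x),\qquad D(t^is^k)=a^{i-k}b^k. \tag{2.1}$$
Thus $(qb^n)^N=1$ in $H$ for all $n\in\mathbb Z$.

We generate $H$ by the *horizontal* letters $a,b,q$ and the *radial* letters $t,t',s,s'$. The letters $a,t,t',s,s'$ are called *foreign*. In any group considered below, $\|w\|$ is the length of $w$ when foreign letters have weight $4N+4$ and all other letters have weight $1$.

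**2.2 Proposition.**

(1) *$H$ satisfies a quadratic isoperimetric inequality.*

(2) *The subgroup $C=\langle b,q\rangle$ of $H$ has presentation $\langle b,q\mid (qb^n)^N,\ n\in\mathbb Z\rangle$.*

(3) *If a word $w$ contains a foreign letter and represents an element of $C$, then it is equal in $H$ to a word $v$ in $b,q$ such that $|v|<\|w\|$ and*
$$Area(wv^{-1})\le K\|w\|\,(\|w\|-|v|).$$

This is proved in Section 5, which depends on nothing in between.

**The rules.** Fix an automatic graph. Adding the diagonal to $\mathcal R$ does not change $g$, so we may assume that $\mathcal R$ contains non-empty words. These are accepted by a connected nondeterministic automaton with one initial state $\iota$, which no transition enters, and one final state $\omega\ne\iota$, which no transition leaves. Let $\mathcal E$ be the set of transitions, and let $(e^-,e^+)\in\Sigma\times\Sigma$ be the label of $e\in\mathcal E$. A *run* is a directed path $\rho$ from $\iota$ to $\omega$. The edges of $\mathcal G_m$ are the pairs $(\rho^-,\rho^+)$ spelled by runs of length $m$.

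Choose a finite vector space $V$ over $\mathbb F_3$, a non-zero $v_0\in V$, and an injection $e\mapsto\bar e$ of $\mathcal E$ into $V$. Put $X=(\Sigma\sqcup\mathcal E)\times V$ and identify $b$ with $(o,0)$. There are two kinds of rule.

*Guesses.* For each $(\sigma,\sigma')\in V^2$ take a graph with vertex set $V$ and a $q$-edge from $\sigma'$ to $\sigma$. For each $v\in V$ and $(x,\xi)\in X$ it has an edge from $v$ to $\xi-v$, with labels $(x,\xi)$ and $(x,\xi+v)$. Either label and either endpoint determine the edge, so this is a rule.

*Tests.* Take two copies of the automaton, each with a $q$-edge added from $\omega$ to $\iota$. In the first copy, give $e$ the labels $(e^-,\bar e)$ and $(e,0)$. In the second, give it the labels $(e^+,\bar e)$ and $(e,\epsilon)$, where $\epsilon=v_0$ if $e$ ends at $\omega$ and $\epsilon=0$ otherwise. Each label determines $e$, so these are rules.

Let $\Omega$ be the set of words that can be reached from a power of $b$ by a sequence of joins. For $c\in\Omega$, let $d(c)$ be the least number of joins required.

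**2.3 Lemma.** *For $m\ge1$, the maximum of $d(c)$ over the words $c\in\Omega$ of length $m$ lies between $m\,g(m)$ and $Km(1+g(m))$.*

*Proof.* Write a positive word of length $m$ as $(w,\xi)$, where $w\in(\Sigma\sqcup\mathcal E)^m$ and $\xi=\sum_{i<m}\xi_iT^i\in V[T]/(T^m)$. Call the set of words with a given $w$ the *fibre* over $w$. A guess sends $\xi$ to $\eta$, where $\eta_i=\xi_i+\sigma_i$ and the successive vertices satisfy $\sigma_0=\sigma$ and $\sigma_{i+1}=\xi_i-\sigma_i$. Hence some guess sends $(w,\xi)$ to $(w,\eta)$ if and only if
$$(1+T)\eta=(1-T)\xi+\sigma\quad\text{for some }\sigma\in V.$$

Every polynomial of degree at most $k$ has the form $(1-T)p+\sigma(1+T)^k$ with $\deg p<k$. By induction, $k$ guesses therefore lead from $0$ to any $p/(1+T)^k$ with $\deg p<k$. So every point of a fibre is within $m$ guesses of $0$.

On the other hand, $k$ guesses applied in either direction lead from $0$ to some $p/r$, where $\deg p<k$ and $r$ is a product of $k$ factors $1\pm T$. If $p/r=v_0T^{m-1}$ then $p\equiv v_0T^{m-1}$ modulo $T^m$. So at least $m$ guesses are needed to pass between $0$ and $v_0T^{m-1}$.

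For each run $\rho$, the tests join $(\rho,0)$ to $(\rho^-,\bar\rho)$ and join $(\rho,v_0T^{m-1})$ to $(\rho^+,\bar\rho)$. They join no other positive words. Thus the words reached from $b^m$ fill the fibres over the vertices and runs in the component of $o^m$, and crossing an edge of $\mathcal G_m$ takes at least $m$ and at most $Km$ joins. This gives both bounds for positive words.

No test applies to a negative word, since no transition enters $\iota$. The guess $(\sigma,\sigma')$ joins $c$ to $c'$ exactly when the guess $(\sigma',\sigma)$ joins $c^{-1}$ to $c'^{-1}$. So the words reached from $b^{-m}$ have $d(c)\le m$. $\square$

**2.4 Presentation of $G$.**

*Generators:* those of $H$, the letters of $X$, and a letter $\theta_v$ for each vertex $v$ of each rule.

*Defining relations:* those of $H$, and $\lambda_1(e)\,\theta_{v'}=\theta_v\,\lambda_2(e)$ for each edge $e$ of a rule, running from $v$ to $v'$.

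Put $B=B(\Omega)$. Apply Lemma 1.4(1) to the graph with one vertex and two loops labelled $b$ and $q$. Together with 2.2(2), it shows that $\langle b,q\rangle\subset B(\Omega')$ is a copy of $C$ whenever $\Omega'$ contains every power of $b$.

**2.5 Lemma.** *$G$ is a multiple HNN extension of $H*_CB$. There is one stable letter for each rule $\Gamma$, and its associated subgroups are the images of $\pi_1\Gamma$ in $B$ under $\lambda_1$ and $\lambda_2$. Moreover, for $c\in\Omega$,*
$$Area((qc)^N)\le N|qc|\,d(c)+K|qc|^2 .$$

*Proof.* If a rule joins $c$ to $c'$, then an annulus of $N|qc|$ cells conjugates $(qc)^N$ to $(qc')^N$. With 2.2(1), this shows that the relators of $B$ hold in $G$ and gives the estimate.

Add these relators to the presentation. Use a maximal tree in each rule to eliminate all but one of its letters $\theta_v$. The remaining relations of the rule say that $\theta^{-1}\lambda_1(\gamma)\theta=\lambda_2(\gamma)$ for $\gamma\in\pi_1\Gamma$. Since $\Omega$ is closed under joins, Lemma 1.4(1) shows that $\lambda_1(\gamma)=1$ in $B$ if and only if $\lambda_2(\gamma)=1$ in $B$. So these relations define an HNN extension. $\square$

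We shall prove that $G$ satisfies the conclusion of Theorem B.

**Section 3: Lower bounds.**

**3.1 Proposition.** *In $G$ we have $Area((qc)^N)\ge|qc|\,d(c)$ for every $c\in\Omega$.*

*Proof.* Let $m=|c|$. For $l\ge0$, let $B_l=B(\Omega_l)$, where $\Omega_l$ consists of those $c'\in\Omega$ with $|c'|\ne m$ or $d(c')\le l$. We prove the following by induction on $l$.

*If a word $U$ in $X\cup\{q\}$ is trivial in $G$ but not in $B_l$, then $Area(U)\ge(l+1)(m+1)$.*

In a least-area diagram for $U$, every $\theta$-corridor is an annulus. Let $U_1,\dots,U_k$ label the outer sides of the outermost annuli. The cells outside these annuli are labelled by relators of $H$. If every $U_i$ were trivial in $B_l$, then $U$ would be trivial in $H*_CB_l$, and hence in $B_l$. So some $U_i$ is non-trivial in $B_l$.

By (2.5), $U_i$ is trivial in $B$. When it is reduced to the empty word by Dehn moves and free reductions, a relator from $\Omega\setminus\Omega_l$ must be used. These moves never increase length, so $|U_i|\ge m+1$. Thus the annulus has at least $m+1$ cells, which settles the case $l=0$.

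Suppose $l>0$, and let $U_i'$ label the inner side of the annulus. Then $U_i$ and $U_i'$ are the two labels of a closed path in a rule. Every word joined to a member of $\Omega_{l-1}$ lies in $\Omega_l$, so $U_i'\ne1$ in $B_{l-1}$ by Lemma 1.4(1). By induction the annulus encloses at least $l(m+1)$ cells, and the assertion follows.

If $d(c)>0$, apply the assertion with $U=(qc)^N$ and $l=d(c)-1$. $\square$

By Lemma 2.3, the Dehn function $f$ of $G$ satisfies $f(Nm+N)\ge m^2g(m)$. Hence $n^2h(n)\preceq f(n)$.

**Section 4: Upper bounds.**

Consider the following operations on a word $w$ in the generators of $G$.

(a) A free reduction.

(b) A Dehn move for $B$.

(c) The replacement given by 2.2(3), applied to a subword in the generators of $H$ that contains a foreign letter and represents an element of $C$.

(d) The replacement of $\theta_v^{-1}\lambda_1(\gamma)\theta_{v'}$ by $\lambda_2(\gamma)$, or of $\theta_v\lambda_2(\gamma)\theta_{v'}^{-1}$ by $\lambda_1(\gamma)$, where $\gamma$ is a path from $v$ to $v'$ in a rule.

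Each operation decreases $\|w\|$.

**4.1 Lemma.** *One of these operations applies to every non-empty word representing $1$ in $G$.*

*Proof.* Suppose that none applies to $w$. We claim that a subword $u$ which has no $\theta$-letters and represents an element of $B$ is a taut word in $X\cup\{q\}$.

It suffices to exclude foreign letters. Write $u=g_0h_1g_1\cdots h_kg_k$, where the $h_i$ are the maximal subwords in $X\cup\{q\}$ that begin and end with letters of $(X\setminus\{b\})^{\pm1}$. Each $h_i$ is taut, so $h_i\notin C$ by Lemma 1.4(2). The $g_i$ are words in the generators of $H$, and by maximality $g_1,\dots,g_{k-1}$ contain foreign letters. Any $g_i$ with a foreign letter lies outside $C$, because (c) does not apply. If there were such a $g_i$, the normal form theorem for $H*_CB$ would give $u\notin B$. This proves the claim.

If $w$ has no $\theta$-letters, it is therefore taut, and so it is empty by (1.2). Otherwise Britton's lemma gives a subword $\theta_v^{-1}u\theta_{v'}$ or $\theta_vu\theta_{v'}^{-1}$, where $u$ has no $\theta$-letters and is equal to the first or second label, respectively, of a path from $v$ to $v'$. By the claim and Lemma 1.4(2), operation (d) applies. $\square$

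**Proof of Theorem B.** Reduce a null-homotopic word $w$ to the empty word by these operations. An operation of type (a), (c) or (d) costs at most $K\|w\|$ relators for each unit by which it lowers the weighted length. Together they cost at most $K\|w\|^2$.

A Dehn move that uses $(qc)^N$ lowers the weighted length by at least $|qc|$. By (2.3) and (2.5), it costs at most $K|qc|^2h(\|w\|)$ relators. So the Dehn moves cost at most $K\|w\|^2h(\|w\|)$ in total. Since $\|w\|\le K|w|$, we obtain $f(n)\preceq n^2h(n)$. Section 3 gives the reverse inequality. $\square$

**Section 5: The proof of Proposition 2.2.**

Conjugation by powers of $t$ already produces the relators $(qa^n)^N$ from $q^N$, but it distorts the subgroup $\langle a,q\rangle$. The letter $s$ converts $a$'s into $b$'s. The point of this section is that the distorted words do not survive the conversion.

**Step 1:** *The quadratic inequality.*

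Map $H$ onto $\mathbb Z/N$ by sending $q$ to $1$ and $A$ to $0$. Write $a_j=q^jaq^{-j}$, and similarly for the other letters. By the Reidemeister–Schreier method, the kernel has generators $a_j,t_j,z_j,s_j$ for $j\in\mathbb Z/N$, and relations
$$t_j=a_jt_{j-1}=t_{j-1}a_j,\qquad s_{j-1}=a_jz_j=z_ja_j,\qquad [z_j,s_j]=1.$$
Realise the first relations by isosceles triangles with base $a_j$ of length $1$ and base angles $5\pi/12$. Realise the second by unit equilateral triangles and the third by unit squares. We check that every embedded loop in the link of the vertex has length at least $2\pi$.

Each of the $3N$ flat tori contributes a circle of length $2\pi$ to the link, and the two ends of an edge are antipodal in it. Let $\mathcal L_1$ be the union of the circles of the first kind and $\mathcal L_2$ the union of the others. Each is a cyclic chain of circles glued along antipodal pairs. They meet in the points $a_j^\pm$.

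Suppose that an embedded loop has length less than $2\pi$. It has fewer than $12$ edges, so we may discard the circles with some index $j$ and regard both chains as linear. A linear chain folds onto any one of its circles without increasing distances, so antipodal points of that circle are at distance $\pi$ in the chain. An embedded loop in a chain is either a single circle or passes through both points of a gluing pair. So our loop lies in neither chain, and it alternates between arcs in $\mathcal L_1$ and arcs in $\mathcal L_2$.

Considering first and last edges, we see that these arcs have length at least $5\pi/6$ and $2\pi/3$ respectively. Hence there are only two arcs. If their endpoints are $a_j^+$ and $a_j^-$, each has length at least $\pi$. Otherwise the second arc also uses a corner of a square, and the total is at least $5\pi/6+2\pi/3+\pi/2=2\pi$. Either way we have a contradiction.

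Thus the complex is non-positively curved, and 2.2(1) follows [BH, II.5.6 and III.$\Gamma$.1.6].

**Step 2:** *Fans.*

A *pinch* is a subword $q^{-1}uq$ with $u\in L(P)$, or $quq^{-1}$ with $u\in R(P)$, where $u$ is $q$-free. A *fan of size $\nu$* is a word $qu_1q\cdots u_{\nu-1}q$, or the inverse of one, in which the $u_l$ are $q$-free and $u_l=R(y_l)^{-1}L(y_{l+1})$ in $A$ for some $y_1,\dots,y_\nu\in P$. In $M$ we then have
$$qu_1q\cdots u_{\nu-1}q=L(y_1)^{-1}q^\nu R(y_\nu).\tag{5.1}$$

**5.2 Lemma.** *A word $W$ without pinches that is trivial in $H$ but not in $M$ contains a fan of size $N-12$.*

*Proof.* Take a diagram for $W$ with the fewest *hubs*, meaning cells labelled $q^{\pm N}$. Call the $q$-corridors that leave hubs *spokes*. The edges of a hub are coherently oriented, so a spoke ends on the boundary or on another hub, of opposite orientation.

Suppose that two spokes joining the same pair of hubs enclose no hub. We may take them to be adjacent. The region between them gives $R(x)=L(x')$ in $M$, and $x=x'$ on applying $\pi$. So $L(x)$ commutes with $q$. The two hubs and the path between them then have boundary label $q^NL(x)q^{-N}L(x)^{-1}$, up to inversion, and this can be filled without hubs. That contradicts minimality. Euler's formula now shows that the hubs in a subdisc, if there are $k$ of them, are joined within it by at most $3k$ spokes.

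If a hub $\Pi$ has at least two spokes to the boundary, order them from the basepoint. Let $\Delta_\Pi$ be the disc cut off by the first and last of them, on the side away from the basepoint. If some $\Delta_\Pi$ has hubs in its interior, let $\Delta$ be one with the fewest. Otherwise let $\Delta$ be the whole diagram.

Suppose that $\Delta$ has $k\ge1$ interior hubs. At most $3(k+1)$ spokes join these to one another or to the hub that defines $\Delta$. So one of them, $\Pi'$, has at most $12$ such spokes, and at least $N-12$ spokes to the boundary. By the choice of $\Delta$, there is no hub inside $\Delta_{\Pi'}$. Hence these spokes are consecutive, and the subword of $W$ between the $l$-th spoke and the next is equal in $M$ to $R(y_l)^{-1}L(y_{l+1})$, up to inversion, where $y_l$ is read along the $l$-th spoke. By Britton's lemma this subword is $q$-free. $\square$

Write $\mathrm{rad}(u)$ for the number of radial letters in $u$, and $|u|_a$ for the number of letters $a^{\pm1}$, and so on. Killing $a$ maps $A$ onto $\bar A=\langle t\rangle*\langle z,b\rangle\cong\mathbb Z*\mathbb Z^2$. The letters $t,t',s,s'$ go to $t,t,bz,z$. For a $q$-free word $u$, the syllables of its image in $\bar A$ give two lower bounds.

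- $\mathrm{rad}(u)$ is at least the sum of the absolute values of the $t$-exponents and $z$-exponents of the syllables.
- $|u|$ is at least the sum of the lengths of the syllables, where $z^mb^n$ has length $\max\{|m|,|n|,|m-n|\}$.

Write the reduced word for $y\in P$ as $t^{i(y)}s^{k(y)}J$, with the first two powers maximal, and put $j(y)=|J|$. The quantities $|i|$, $|k|$ and $j$ do not increase on passing to a prefix $p$ of $y$, and $j(y)\le j(p)+|y|-|p|$.

**5.3 Lemma.** *Let $u$ be a $q$-free word equal to $R(y)^{-1}L(y')$. Let $p$ be the longest common prefix of $y$ and $y'$. Put $e=|u|-|y^{-1}y'|$ and $e'=\mathrm{rad}(u)-|y^{-1}y'|$. Then*
$$2j(p)\le e',\qquad |k(p)|\le e,\qquad |i(p)|\le e+j(y)+j(y').$$

*Proof.* Applying $\pi$ gives $0\le e'\le e$. For the first two inequalities we may therefore assume $k(p)\ne0$. Then $y=t^is^{k}J$ and $y'=t^is^{k'}J'$ with $kk'>0$, and
$$|y^{-1}y'|=|J|+|J'|+|k-k'|-2j(p).$$
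The normal form of $u$ in $\bar A$ consists of the image of $R(J)^{-1}$, the non-trivial syllable $z^{k'-k}b^{k'}$, and the image of $L(J')$. So $\mathrm{rad}(u)\ge|J|+|J'|+|k-k'|$ and $|u|\ge|J|+|J'|+\max\{|k|,|k'|\}$. Both inequalities follow, since $|k(p)|=\min\{|k|,|k'|\}$.

Let $\epsilon(y)$ be the exponent sum of $t$ in $y$. Consider the two maps $A\to\mathbb Z$ with $a,b\mapsto1$ and $z\mapsto-1$, and with $t\mapsto0$ and $t\mapsto1$ respectively. They send $u$ to $\epsilon(y)$ and $\epsilon(y')$. Both kill $s$ and $s'$; the first kills $t$ and the second kills $t'$. Hence
$$|\epsilon(y)|+|\epsilon(y')|\le2(e-e')+|u|_t+|u|_{t'}\le 2e+|i(y)-i(y')|+j(y)+j(y').$$
For the last step, note that $|u|_t+|u|_{t'}$ exceeds the number of letters $t^{\pm1}$ in $y^{-1}y'$ by at most $e'$. The third inequality follows because $|\epsilon(y)|\ge|i(y)|-j(y)$, likewise for $y'$, and $|i(y)|+|i(y')|-|i(y)-i(y')|=2|i(p)|$. $\square$

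**Step 3:** *Removing pinches and fans.*

Put $\Phi(w)=|w|_b+|w|_q+2|w|_a+(4N+3)\,\mathrm{rad}(w)$, and let $\nu=N-13$.

**5.4 Lemma.** *A pinch, or a fan of size $\nu$, can be replaced by a word equal to it in $H$ in such a way that $\Phi$ drops by at least half the number of its horizontal letters.*

*Proof.* A pinch is equal to $R(x)$ or $L(x)$ with $|x|\le\mathrm{rad}(u)$, and this word has no horizontal letters.

For a fan, let $p_l,e_l,e_l'$ be the quantities that Lemma 5.3 attaches to $u_l$. Put $E=\sum e_l$ and $E'=\sum e_l'$. The fan has $E-E'+\nu$ horizontal letters. Let $p$ be the shortest of the $p_l$; it is a prefix of every $y_l$. Put $i=i(p)$, $k=k(p)$ and $\hat p=t^is^k$. By (5.1) and (2.1), the fan is equal in $H$ to
$$L(y_1^{-1}\hat p)\;(qa^{i-k}b^k)^{-13}\,(a^{i-k}b^k)^{-1}\;R(\hat p^{-1}y_\nu).$$
This is the replacement word.

For $1<l<\nu$ let $\sigma_l=|y_l|-\max\{|p_{l-1}|,|p_l|\}$, and put $S=2\sum\sigma_l$. Then
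$$\sum_l|y_l^{-1}y_{l+1}|=(|y_1|-|p_1|)+\sum_{1<l<\nu}\big||p_{l-1}|-|p_l|\big|+(|y_\nu|-|p_{\nu-1}|)+S\ \ge\ |p^{-1}y_1|+|p^{-1}y_\nu|+S.$$
The replacement has $|p^{-1}y_1|+|p^{-1}y_\nu|+2j(p)$ radial letters, and $2j(p)\le\min e_l'\le E'/2$. So the number of radial letters drops by at least $S+E'/2$.

By Lemma 5.3, $j(y_l)\le\sigma_l+\frac12(e_{l-1}+e_l)$ for $1<l<\nu$, and $|i|+|k|\le2e_l+j(y_l)+j(y_{l+1})$ for every $l$. Summing over $2\le l\le\nu-2$ gives
$$(\nu-3)(|i|+|k|)\le4E+S.$$
Since $\nu-3=384$, the fourteen copies of $a^{i-k}b^k$ contribute at most $42(|i|+|k|)\le\frac12(E+S)$ to $\Phi$. So $\Phi$ drops by at least
$$(S+E')+(E-E')+(\nu-13)-\tfrac12(E+S)\ \ge\ \tfrac12(E+\nu).\qquad\square$$

Call a word *tight* if it has no pinch and no fan of size $\nu$. Observe that a freely reduced word in $b,q$ has no pinches, because $\pi(b)=1$.

**5.5 Lemma.** *Let $w$ be tight, and let $v_1$ be a word in $b,q$ with $v_1=w$ in $H$. By inserting words $(qb^n)^{\pm N}$ and reducing freely, one can turn $v_1$ into a reduced word $v$ with $v=w$ in $M$.*

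*Proof.* Among the reduced words obtainable in this way, choose $v$ so that the element $wv^{-1}\in M$ has the fewest $q$-letters in its reduced form. That form is $W=w'\gamma v'^{-1}$, where $w'$ and $v'$ are prefixes of $w$ and $v$, and $\gamma$ is $q$-free.

Suppose $W\ne1$ in $M$. By (5.2), $W$ contains a fan of size $\nu+1$. As $w$ is tight, at least two of its $q$-letters lie in $v'^{-1}$. So some $u_l$ is a subword $b^n$ of $v'^{\pm1}$. Applying $\pi$ gives $y_l=y_{l+1}$, and then $(qb^n)^N=L(y_l)^{-1}q^NL(y_l)$ by (2.1). Inserting the inverse of this word before $qu_l$ changes the exponent of $q$ in (5.1) from $N-12$ to $-12$. The insertion takes place within $v^{-1}$, so this contradicts the choice of $v$. $\square$

The elements $b,q$ generate a free subgroup of rank two in $M$. Taking $w$ to be empty therefore proves 2.2(2).

**Step 4:** *Comparing a tight word with a word in $b,q$.*

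Let $w$ and $v$ be as in Lemma 5.5. By Britton's lemma,
$$w=u_0q^{\varepsilon_1}u_1\cdots q^{\varepsilon_r}u_r,\qquad v=b^{n_0}q^{\varepsilon_1}b^{n_1}\cdots q^{\varepsilon_r}b^{n_r},\qquad u_l=X_l^{-1}b^{n_l}Y_{l+1}\ \text{ in }A.$$
Here $X_0=Y_{r+1}=1$, and there are $x_l\in P$ such that $(Y_l,X_l)$ is $(L(x_l),R(x_l))$ if $\varepsilon_l=1$ and is $(R(x_l),L(x_l))$ if $\varepsilon_l=-1$. With $x_0=x_{r+1}=1$, we have $\pi(u_l)=x_l^{-1}x_{l+1}$.

**5.6 Lemma.** $\sum_l|x_l|\le2|w|_a+(4N+2)\,\mathrm{rad}(w)$.

*Proof.* Write $x_l=s^{k_l}T_l$, where $T_l$ is empty or begins with $t^{\pm1}$. Fix $i$ with $\varepsilon_i=1$. Let $\rho_i$ be the number of radial letters in those of $u_i,\dots,u_{i+N-1}$ that exist. We claim that $|T_i|\le\rho_i$.

Suppose not, and put $k=k_i$. Assume inductively, for some $l$ with $i\le l<i+N$, that $\varepsilon_l=1$, that $k_l=k$, and that $|T_l|$ exceeds the number of radial letters in $u_l,\dots,u_{i+N-1}$. Since $x_{l+1}=x_l\pi(u_l)$, we get $k_{l+1}=k$ and $|T_{l+1}|\ge|T_l|-\mathrm{rad}(u_l)>0$. In particular $l<r$.

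In the image of $u_l$ in $\bar A$, the parts coming from $T_l$ and $T_{l+1}$ are separated by $b^{n_l+k}$ if $\varepsilon_{l+1}=1$, and by $b^{n_l}$ if $\varepsilon_{l+1}=-1$. This power of $b$ must be trivial, as otherwise $\mathrm{rad}(u_l)\ge|T_l|$. Since $v$ is reduced, it follows that $\varepsilon_{l+1}=1$ and $n_l=-k$. The induction continues.

Now let $y=t^{-k}s^{-k}$, so that $D(y)=b^{-k}$. Then $u_l=R(yx_l)^{-1}L(yx_{l+1})$ for $N$ consecutive values of $l$. So $w$ contains a fan of size $\nu$. This contradiction proves the claim.

Next map $A$ onto the free group $F(a,b)$ by killing $t$ and $z$. The image of $R(x_i)$ is $a^\kappa$, where $|\kappa|\ge|k_i|-|T_i|$. The image of $u_i$ is $a^{-\kappa}b^{n_i}$ followed either by a power of $b$ or, if $\varepsilon_{i+1}=-1$, by a power of $a$. In the latter case $n_i\ne0$. So $|\kappa|\le|u_i|_a+\mathrm{rad}(u_i)$, and
$$|x_i|\le|u_i|_a+\mathrm{rad}(u_i)+2\rho_i .$$
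If $\varepsilon_i=-1$, inverting $w$ and $v$ gives the same estimate with the $u_l$ to the left of $q^{\varepsilon_i}$. Each $u_l$ is adjacent to at most two $q$-letters and contributes to at most $2N$ of the $\rho_i$. The lemma follows by summing over $i$. $\square$

**5.7 Lemma.** *We have $|v|\le\Phi(w)$. If $w$ has $\phi$ foreign letters, then $Area(wv^{-1})\le K\phi\,\Phi(w)$.*

*Proof.* Apply the map $A\to\mathbb Z$ that sends $b$ to $1$ and kills $a,t,z$. It kills $R(P)$, so $\sum|n_l|\le|w|_b+\mathrm{rad}(w)+\sum|x_l|$. By (5.6), $|v|\le\Phi(w)$.

A diagram for $wv^{-1}$ is assembled from $q$-corridors of total area $\sum|x_l|\le K\phi$ and diagrams over $A$ for the words $X_lu_lY_{l+1}^{-1}b^{-n_l}$. Rewrite these words in $t,a,z,b$, at bounded cost per foreign letter. Each then has length at most $K\Phi(w)$, and together they have at most $K\phi$ letters other than $b^{\pm1}$.

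A null-homotopic word in the right-angled Artin group $A$ can be reduced by repeatedly commuting a letter along to the next occurrence of its inverse. If the word has length $\ell$, and $\ell'$ letters other than $b^{\pm1}$, then cancelling a pair of $b$'s costs at most $\ell'$ relators and cancelling any other pair costs at most $\ell$. So its area is at most $\ell\ell'$. This gives the bound. $\square$

**Step 5:** *The proof of 2.2(3).*

Let $w$ represent an element of $C$ and have $\phi\ge1$ foreign letters. Apply Lemma 5.4 repeatedly until a tight word $\tilde w$ is reached. Let $\tau$ be the number of horizontal letters of $w$ that take part in some replacement. Then $\Phi(\tilde w)\le\Phi(w)-\tau/2$.

The word $\tilde w$ arises from $w$ by exchanging disjoint subwords, of total length at most $\tau+\phi$, for words equal to them in $H$ with no greater value of $\Phi$. By Step 1, $Area(w\tilde w^{-1})\le K(\tau+\phi)^2$. Also $\tilde w$ has at most $K(\tau+\phi)$ foreign letters.

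Lemmas 5.5 and 5.7, applied to $\tilde w$, now give a word $v$ in $b,q$ with
$$|v|\le\Phi(w)-\tau/2,\qquad Area(wv^{-1})\le K\|w\|(\tau+\phi).$$
Finally $\|w\|\ge\Phi(w)+\phi$, so $\|w\|-|v|\ge\phi+\tau/2$. This completes the proof of Proposition 2.2, and with it that of Theorem B. $\square$

**Section 6: The proof of Theorem A.**

The groups $\mathbb Z$ and $\mathbb Z^2$ give the exponents $1$ and $2$, and there are none in between. Two propositions complete the proof.

**6.1 Proposition.** *Every $\alpha\ge2$ in $\mathrm{IP}$ is a max–min number.*

*Proof.* Let $f\simeq n^\alpha$ be the Dehn function of a finite presentation. Then $\log f(n)=\alpha\log n+O(1)$ for large $n$. A *certificate* for a word is an expression for it as a product of conjugates of relators. Certificates can be checked in polynomial time. From a least-area diagram for a word of length at most $n$ one reads off a certificate with the fewest possible factors and with conjugators of length $O(n+f(n))$. So there is an integer $k$ such that, for large $n$, the word and this certificate can be encoded in $n^k$ bits.

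Given $\ell$, put $n=\lfloor\ell^{1/k}\rfloor$. Let $\mu(x,y)=0$ unless $x$ encodes, with padding, a word of length at most $n$ that is not freely trivial, together with a certificate for it. In that case let $r$ be the number of factors in the certificate, or the number in $y$ if $y$ encodes a certificate for the same word with fewer factors. Put $\mu(x,y)=\lfloor\log_2r\rfloor/\lfloor\log_2n\rfloor$. For large $\ell$,
$$\max_x\min_y\mu(x,y)=\frac{\lfloor\log_2f(n)\rfloor}{\lfloor\log_2n\rfloor}=\alpha+O(1/\log\ell).\qquad\square$$

**6.2 Proposition.** *If $\alpha>2$ is a max–min number, then there is an automatic graph whose radius lies between two positive multiples of $m^{\alpha-2}$ for all large $m$.*

*Proof.* Let $\mu$ define $\alpha$. Put $\epsilon=\frac12\min\{1,\alpha-2\}$, and fix an integer $\beta>\alpha$ and a large integer $k$. Given $m$, let $\lambda=\lfloor\log_2m\rfloor$ and $\ell=2^{\lfloor\lambda/k\rfloor}$. For $x,y\in\{0,1\}^\ell$, let $\kappa(x,y)$ be the integer in $[0,\beta\lambda]$ nearest to $\lfloor(\mu(x,y)-2)\lambda\rfloor$. Put $\kappa(x)=\min_y\kappa(x,y)$. Since $\kappa(x,y)$ is a monotone function of $\mu(x,y)$ and $\lambda/\log\ell$ is bounded for large $m$,
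$$\max_x\kappa(x)=(\alpha-2)\lambda+O(1).\tag{6.3}$$

*The verifier.* A *configuration* is a word of length $m$ with several tracks. The input tracks hold two binary strings $x,y$, padded with blanks, and an integer $0\le j<2^m$ in binary. Another track holds a binary clock. The rest are work tracks, with a head and a state. A configuration is *initial* if the clock reads $0$, the work tracks are blank, and the head is at the left end in the start state.

The verifier is deterministic. Each step is a Turing machine move or a finite-state pass over the whole word. It leaves the input unchanged and adds $1$ to the clock. So the step relation is regular. From an initial configuration the verifier does the following.

1. It marks every cell and repeatedly halves the number of marks, counting the passes. This finds $\lambda$ in $O(\log m)$ steps.
2. Working as a Turing machine, it computes $\ell$ and rejects unless $|x|=|y|=\ell$. It then computes $\kappa(x,y)$ and moves its head to that position. Only the first $\ell+1$ cells of the tracks holding $x$ and $y$ need be read.
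3. In one pass it accepts if $j\ge2^{\kappa(x,y)}$, and rejects otherwise.

The running time is bounded by a polynomial in $\ell$ whose degree does not depend on $k$. Choose $k$ so that this bound is some $\tau=O(m^\epsilon)$. For large $m$ there is then enough room for the computation and the clock.

Consider the undirected graph of steps. Each configuration has at most one successor. So the component of an initial configuration consists of the configurations that lead to the same halting configuration. The clock of the latter reads at most $\tau$, so the component has diameter at most $2\tau$. It contains no other initial configuration, since the input never changes.

*The automatic graph.* We use disjoint alphabets for the word $o^m$, for two copies of the graph of steps, and for *counters* $(x,j)$, where $x$ is a padded binary string and $0\le j<2^m$. Add edges as follows; each family is regular.

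- Join $o^m$ to every initial configuration in the first copy.
- Join every accepting configuration in the first copy to its twin in the second.
- Join the initial configuration with input $(x,y,j)$ in the second copy to the counter $(x,j)$.
- Join $(x,j)$ to $(x,j+1)$.

The second copy serves to undo the computation, as in Bennett's reversible simulation [Be].

An excursion from the counter $(x,j)$ through configurations can end only at $(x,j)$ or at $o^m$. It can end at $o^m$ exactly when $|x|=\ell$ and $j\ge2^{\kappa(x)}$, and then length $O(\tau)$ suffices. So the counters in the component of $o^m$ are those with $|x|=\ell$, and the distance from $o^m$ to $(x,j)$ is
$$\max\{0,\,2^{\kappa(x)}-j\}+O(\tau).$$
Every other vertex of the component is within $O(\tau)$ of $o^m$ or of such a counter. Hence $g(m)=\max_x2^{\kappa(x)}+O(m^\epsilon)$, and (6.3) completes the proof. $\square$

Theorem B, applied with $h(m)=(m+1)^{\alpha-2}$, now gives a finitely presented group with Dehn function $\simeq n^\alpha$. This proves Theorem A.

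**Section 7: The proof of Theorem C.**

(1) Every member of $\mathrm{IP}$, including $1$, is a max–min number. Let $\mu_1$ and $\mu_2$ define $\alpha$ and $\beta$. Replacing $\mu_i$ by $\max\{\mu_i,0\}$, we may assume that both are non-negative. Cut two blocks of length $\lfloor\ell/2\rfloor$ from each of $x$ and $y$. The sum and the product of $\mu_1(x_1,y_1)$ and $\mu_2(x_2,y_2)$ define $\alpha+\beta$ and $\alpha\beta$. For rational $r>0$, the function $r\mu_1$ defines $r\alpha$. Now apply Theorem A.

(2) Let $S$ be such a set. There are an integer $c$ and a polynomial-time predicate $Q$, with values $0$ and $1$, such that $k\in S$ if and only if $\exists x_k\,\forall y_k\ Q(k,x_k,y_k)=1$, where $x_k$ and $y_k$ have length $2^{c4^k}$. Given strings $x,y$ of length $\ell$, cut from them blocks $x_k,y_k$ for $k\le k_0$, with $k_0$ as large as possible. Put
$$\mu(x,y)=2+\sum_{k\le k_0}4^{-k}Q(k,x_k,y_k).$$
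Since $4^{-k_0}=O(1/\log\ell)$, this function defines $\alpha=2+\sum_{k\in S}4^{-k}$. So $\alpha\in\mathrm{IP}$ by Theorem A. An approximation to $\alpha$ with error at most $4^{-k-1}$ determines whether $k\in S$. By hypothesis, such an approximation can be computed in time $2^{O(4^k)}$. $\square$

**References.**

[BB] N. Brady and M. R. Bridson, *There is only one gap in the isoperimetric spectrum*, Geom. Funct. Anal. 10 (2000), 1053–1070.

[BBFS] N. Brady, M. R. Bridson, M. Forester and K. Shankar, *Snowflake groups, Perron–Frobenius eigenvalues and isoperimetric spectra*, Geom. Topol. 13 (2009), 141–187.

[Be] C. H. Bennett, *Logical reversibility of computation*, IBM J. Res. Develop. 17 (1973), 525–532.

[BH] M. R. Bridson and A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.

[Bo] B. H. Bowditch, *A short proof that a subquadratic isoperimetric inequality implies a linear one*, Michigan Math. J. 42 (1995), 103–107.

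[Br] M. R. Bridson, *Fractional isoperimetric inequalities and subgroup distortion*, J. Amer. Math. Soc. 12 (1999), 1103–1118.

[DL] W. Dicks and I. J. Leary, *Presentations for subgroups of Artin groups*, Proc. Amer. Math. Soc. 127 (1999), 343–348.

[Gr] M. Gromov, *Hyperbolic groups*, in Essays in Group Theory, Springer, 1987, 75–263.

[KP] J. Kari and P. Papasoglu, *Deterministic aperiodic tile sets*, Geom. Funct. Anal. 9 (1999), 353–369.

[LS] R. C. Lyndon and P. E. Schupp, *Combinatorial Group Theory*, Springer, 1977.

[Lu] V. Lukkarila, *The 4-way deterministic tiling problem is undecidable*, Theoret. Comput. Sci. 410 (2009), 1516–1533.

[Ol] A. Yu. Olshanskii, *Polynomially-bounded Dehn functions of groups*, J. Comb. Algebra 2 (2018), 311–433.

[Sa] M. V. Sapir, *The isoperimetric spectrum of finitely presented groups*, J. Comb. Algebra 2 (2018), 435–441.

[SBR] M. V. Sapir, J.-C. Birget and E. Rips, *Isoperimetric and isodiametric functions of groups*, Ann. of Math. 156 (2002), 345–466.

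[St] J. R. Stallings, *Topology of finite graphs*, Invent. Math. 71 (1983), 551–565.
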